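\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage{algorithm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\supp}{supp}

\title{Sharp Sparsity Thresholds for Inference of\\ Average Treatment Effects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much sparsity is needed to estimate an average treatment effect in the
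linear-logistic model with $p\gg n$ confounders. Let $s_-$ and $s_+$ be the smaller and the larger
of the sparsity levels of the outcome model and the propensity model. Estimation at the $\sqrt n$
rate is possible if and only if $s_-\log(p/n)=O(\sqrt n)$. The semiparametric efficiency bound can
be attained if and only if $s_-\log(p/n)=o(\sqrt n)$ and $s_+\log(p/n)=o(n)$. The conjectured
minimal sparsity level $\sqrt n/\log p$ is therefore correct when $p\ge n^{1+\epsilon}$, and
incorrect when $p=n^{1+o(1)}$. In the first case both thresholds are reached by one estimator, which
runs in polynomial time and does not need to know either sparsity level.
\end{abstract}

\section{Introduction}

Observational studies often adjust for more confounders than they have observations, and inference
then rests on sparsity. This paper asks exactly how much of it is required. We observe $n$
independent copies of $(X,W,Y)\in\RR^p\times\{0,1\}\times\RR$, where $Y=Y(W)$ and the potential
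outcomes $\{Y(0),Y(1)\}$ are independent of the treatment $W$ given $X$. The target is
$\tau=\EE[Y(1)-Y(0)]$. For the response surfaces $m_w(x)=\EE[Y(w)\mid X=x]$ and the propensity score
$e(x)=\PP(W=1\mid X=x)$ we consider the model
\begin{equation}\label{eq:model}
m_w(x)=x'\beta_{(w)},\qquad e(x)=\Lambda(x'\theta),\qquad
\|\beta_{(w)}\|_0\le s_\beta,\qquad \|\theta\|_0\le s_\theta,
\end{equation}
where $\Lambda(z)=1/(1+\exp(-z))$ and one coordinate of $X$ may be an intercept. The benchmark for
precision is the efficiency bound $V_*=\EE\psi^2$ of \citet{hahn}, with
\begin{equation}\label{eq:psi}
\psi=m_1(X)-m_0(X)+\frac{W\{Y-m_1(X)\}}{e(X)}-\frac{(1-W)\{Y-m_0(X)\}}{1-e(X)}-\tau .
\end{equation}

Augmented inverse-propensity weighting \citep[AIPW;][]{rrz} with cross-fitting attains $V_*$ when
$s_\beta s_\theta\log^2p=o(n)$ \citep{dml}. \citet{bwz} showed that the product is not the relevant
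quantity. For bounded covariates and bounded $\|\theta\|_1$, their estimator attains $V_*$ if
\begin{equation}\label{eq:bwz}
s_\beta=o\Big(\frac{\sqrt n}{\log p}\Big),\ \ s_\theta=o\Big(\frac{n}{\log p}\Big)
\qquad\text{or}\qquad
s_\theta=o\Big(\frac{\sqrt n}{\log p}\Big),\ \ s_\beta=O\Big(\frac{n^{3/4}}{\log p}\Big),
\end{equation}
a property that they call sparsity double robustness. Later work has enlarged the region
\eqref{eq:bwz}, but has not located its true boundary.

Our main finding is a description of that boundary whenever $p/n\to\infty$. With
$s_-=\min(s_\beta,s_\theta)$ and $s_+=\max(s_\beta,s_\theta)$,
\begin{align}
\sqrt n\text{-consistency is possible}&\iff s_-\log(p/n)=O(\sqrt n),\label{eq:iff1}\\
V_*\text{ is attainable}&\iff s_-\log(p/n)=o(\sqrt n)\ \text{ and }\ s_+\log(p/n)=o(n).\label{eq:iff2}
\end{align}
The two models enter symmetrically. The sparser one decides the rate of convergence, and the denser
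one decides whether the constant $V_*$ can be reached. The logarithm is $\log(p/n)$ rather than
$\log p$. For instance, if $p=n\log n$, then $\sqrt n$-consistency extends to
$s_-\asymp\sqrt n/\log\log n$, with no model at all for the other nuisance function.

\subsection{Related Work}

\citet{aiw} obtain $\sqrt n$-consistency for $s_\beta=o(\sqrt n/\log p)$ and an arbitrary propensity
score. \citet{ws} obtain it for an arbitrary outcome model when $s_\theta=o(\sqrt n/\log p)$ and
$s_\theta\log n\log^2p=o(n)$. Their estimator attains $V_*$ if also
$s_\beta=o(n/(\log n\log p))$, which improves on the exponent $3/4$ in \eqref{eq:bwz}.

Closest to our work is \citet{lww}. They give a single estimator that is $\sqrt n$-consistent and
asymptotically normal when $s_-=o(\sqrt n/\log p)$, and they allow nonlinear outcome links, which we
do not. They ask for the necessary and sufficient sparsity condition, suggest that it is the one
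just stated, and leave efficiency open. In the model \eqref{eq:model}, the equivalences
\eqref{eq:iff1} and \eqref{eq:iff2} settle both questions. The suggested order $\sqrt n/\log p$ is
the right one precisely when $\log(p/n)\asymp\log p$.

Lower bounds have mostly concerned coefficients in linear regression. \citet{cg} find the rate
$n^{-1/2}+s\log p/n$ for $s\le p^{1/2-\epsilon}$; see also \citet{jm18}, \citet{bz} and \citet{xh}.
\citet{bcnz} give lower bounds over approximately sparse classes, which do not contain the exactly
sparse ones. \citet{lu} treats dense coefficients with $p\asymp n$. In the Gaussian sequence model,
\citet{cct} show that quadratic functionals involve $\log(1+p/s^2)$, which is the origin of our
logarithm at $s\approx\sqrt n$. The difficulty here is to achieve it with an unknown covariate
distribution and a logistic link. That a response surface too complex to estimate can prevent
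efficiency goes back to \citet{rr}.

Our constructions use several existing ideas. The two balancing programs in
Algorithm~\ref{alg} are variants of those of \citet{aiw} and \citet{ws}, and \citet{lww} also
calibrate both nuisance functions. The clipping rule that combines the two programs appears to be
new. For $p$ close to $n$ we use the $\ell_1$-quotient property of random matrices
\citep{lprt,woj}, local case-control sampling \citep{fh}, approximate inverses defined by
constraints \citep{jm14}, and a second-order correction in the spirit of \citet{hoif}.

\section{Estimation with Clipped Corrections}\label{sec:method}

We describe the estimation of $\mu=\EE Y(1)$ and drop the index $w=1$. The control mean is handled
by exchanging $W$ and $1-W$. Write $q=1/e$. Given pilot estimates $\hat\beta$ and $\hat e$ from
independent data, let $\hat q=1/\hat e$ and $d=m(X)-X'\hat\beta$. The bias of AIPW is
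\begin{equation}\label{eq:bias}
B=\EE[(e\hat q-1)\,d].
\end{equation}
This section explains informally how we remove it. Proofs are in the appendix.

\subsection{Two Balancing Programs}

If $\beta$ is sparse, then $d=X'(\beta-\hat\beta)$ with $\|\beta-\hat\beta\|_1$ small. It is then
enough to perturb the weights $\hat q$ by some $b$ so that they balance every covariate. If instead
$\theta$ is sparse, then $e-\hat e\approx\hat e(1-\hat e)X'(\theta-\hat\theta)$. It is then enough to
subtract the average of $(W-\hat e)h$, for some $h$ that has nearly the same weighted covariate
moments as $\hat qd$. This $h$ must not depend on the treatments that it multiplies, so the target
moments are estimated on a separate fold. In both cases we choose the perturbation of least norm.

\subsection{Clipping and sample splitting}

Each correction estimates $-B$ when its own model is sparse, so simply adding them may count the
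bias twice. We also cannot rely on the data to reveal which model is sparser. We instead clip each
correction at the mean square of its own perturbation. Write $[x]_K=\max\{-K,\min(x,K)\}$. The rule
rests on the elementary fact that
\begin{equation}\label{eq:clip}
|x|\le\rho\sqrt N\quad\Longrightarrow\quad\big|x-[x]_N\big|\le(\rho\sqrt N-N)_+\le\rho^2/4 .
\end{equation}
Let $\rho_\beta$ and $\rho_\theta$ be the orders of the $L^2$ errors of the pilots. The weight
perturbation has mean square $N\lesssim\rho_\theta^2$, so its clipped correction is
$O(\rho_\theta^2)$ and is harmless if $\theta$ is sparse. By \eqref{eq:clip}, clipping changes that
correction by only $O(\rho_\beta^2)$, so it is still effective if $\beta$ is sparse. The other
correction behaves symmetrically.

\begin{algorithm}[ht]
\caption{AIPW with clipped corrections}\label{alg}
\medskip
The input consists of three folds of equal size, with sample averages $\EE_1,\EE_2,\EE_3$, a
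constant $M$, the radius $R=M^{3/2}$, and $\lambda=c_\lambda\sqrt{\log p/n}$.
\begin{enumerate}
\item Compute the pilots
\begin{align*}
\hat\theta&=\argmin_{\|\alpha\|_2\le R}\ \EE_1[\log(1+\exp(X'\alpha))-WX'\alpha]+\lambda\|\alpha\|_1,\\
\hat\beta&=\argmin_{\|\alpha\|_2\le R}\ \EE_1[\tfrac12W(Y-X'\alpha)^2]+\lambda\|\alpha\|_1 .
\end{align*}
Set $\hat e=\Lambda([X'\hat\theta]_{M+1})$, $\hat q=1/\hat e$ and $\hat\varepsilon=Y-X'\hat\beta$.
\item Over vectors indexed by the third fold, solve
\begin{align*}
\hat b&=\argmin\big\{\EE_3b^2:\ \|\EE_3[\{W(\hat q+b)-1\}X]\|_\infty\le\lambda\big\},\\
\hat h&=\argmin\big\{\EE_3h^2:\ \|\EE_3[\hat e(1-\hat e)hX]-\EE_2[W(\hat q-1)\hat\varepsilon X]\|_\infty\le\lambda\big\}.
\end{align*}
If a program is infeasible, use the zero vector.
\item With $C_b=\EE_3[W\hat b\hat\varepsilon]$, $N_b=\EE_3\hat b^2$, $C_h=\EE_3[(\hat e-W)\hat h]$ and
$N_h=\EE_3\hat h^2$, return
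\[
\hat\mu=\EE_3[X'\hat\beta+W\hat q\hat\varepsilon]+[C_b]_{N_b}+[C_h]_{N_h}.
\]
\end{enumerate}
\end{algorithm}

We average the output of Algorithm~\ref{alg} over the three cyclic orderings of the folds, and let
$\hat\tau$ be the difference between the two treatment arms. The variance estimate is
$\hat V=n^{-1}\sum_i\hat\psi_i^2$, where $\hat\psi_i$ is \eqref{eq:psi} evaluated at $\hat\tau$ and at
the pilots that were applied to observation $i$.

\subsection{Dimensions close to the sample size}

In Algorithm~\ref{alg}, each relevant covariate contributes a coefficient error and an imbalance,
both of order $\sqrt{\log p/n}$. Neither order is forced on us. A screening step can retain $o(n)$
covariates so that the omitted coefficient errors are on average of order $\sqrt{\log(p/n)/n}$. With
$n$ free weights we can then balance the retained covariates exactly, and all others to the same
order. If the propensity model is the sparser one, the curvature of $\Lambda$ leaves a quadratic
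bias of order $s_\theta\log p/n$, which has to be estimated as well. Section~\ref{sec:narrow}
carries this out.

\section{Formal Results}

Throughout, $M$ is a fixed constant that exceeds a sufficiently large absolute constant, and
$\|\cdot\|_{\psi_2}$ is the sub-Gaussian (Orlicz) norm.

\begin{assumption}[Design]\label{as:design}
For every unit vector $v$, $\|X'v\|_{\psi_2}\le M$ and $\EE(X'v)^2\ge1/M$.
\end{assumption}

\begin{assumption}[Overlap and tails]\label{as:tails}
Almost surely $|\Lambda^{-1}(e(X))|\le M$. For $w\in\{0,1\}$, $\|m_w(X)\|_{\psi_2}\le M$, and
conditionally on $X$ the error $Y(w)-m_w(X)$ has $\psi_2$-norm at most $M$.
\end{assumption}

Let $\Pc=\Pc(s_\beta,s_\theta)$ be the set of laws that satisfy \eqref{eq:model} and both
assumptions. The sparsity levels lie in $\{2,3,\dots\}\cup\{\infty\}$, where $\infty$ means that the
corresponding model is not imposed. They and $p$ may depend on $n$. All $O_P$ and $o_P$ statements
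are uniform over $\Pc$, that is, they hold along every sequence of laws in $\Pc$.

We say that $V_*$ is \emph{attainable} if some sequence of estimators $\bar\tau$ satisfies
\begin{equation}\label{eq:attain}
\limsup_{n\to\infty}\ \sup_{P\in\Pc}\Big(\EE_P\min\{n(\bar\tau-\tau)^2,K\}-V_*(P)\Big)\le0
\qquad\text{for every }K>0 .
\end{equation}
This is a weak requirement. It asks for neither normality nor regularity, and the estimator may be
randomized and may know $s_\beta$ and $s_\theta$.

\begin{thm}\label{thm:main}
Suppose that $p/n\to\infty$, and let $L=\log(p/n)$.
\begin{itemize}
\item[\rm(i)] {\rm(Root-$n$ consistency)} An estimator with $\bar\tau-\tau=O_P(n^{-1/2})$ exists if
and only if $s_-L=O(\sqrt n)$.
\item[\rm(ii)] {\rm(Efficiency)} $V_*$ is attainable if and only if $s_-L=o(\sqrt n)$ and
$s_+L=o(n)$. In that case there are estimators $\bar\tau$ and $\bar V$ with
\[
\sqrt n(\bar\tau-\tau)=n^{-1/2}\sum_{i=1}^n\psi_i+o_P(1),\qquad\bar V=V_*+o_P(1).
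\]
If $V_*$ is bounded away from zero, then $\sqrt n(\bar\tau-\tau)/\sqrt{\bar V}$ is asymptotically
standard normal.
\item[\rm(iii)] {\rm(Minimax rate)} Let $s_-\le\max(\sqrt n,p^{1/2-\epsilon})$ for a fixed
$\epsilon\in(0,1/2)$, and put $r_n=\min\{1,\,n^{-1/2}+s_-L/n\}$. Some estimator has
$\bar\tau-\tau=O_P(r_n)$. For some $c>0$ and all large $n$, every estimator has
$\sup_{P\in\Pc}P(|\bar\tau-\tau|\ge cr_n)\ge1/4$.
\end{itemize}
\end{thm}

If $p\ge n^{1+\epsilon}$, then $L\asymp\log p$. The next result shows that the estimator of
Section~\ref{sec:method} then achieves everything that Theorem~\ref{thm:main} declares possible. It
solves only convex programs, and its tuning depends only on $M$, $n$ and $p$.

\begin{thm}\label{thm:adaptive}
Let $\log p\le n\le p$, and let $c_\lambda$ be a sufficiently large constant depending on $M$. With
$\rho_\pm^2=\min\{1,s_\pm\log p/n\}$,
\begin{equation}\label{eq:expansion}
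\hat\tau-\tau=\frac1n\sum_{i=1}^n\psi_i+O_P\Big(\rho_-^2+\frac{\rho_+}{\sqrt n}\Big).
\end{equation}
If $\rho_+\to0$, then $\hat V=V_*+o_P(1)$.
\end{thm}

Theorem~\ref{thm:adaptive} covers both cases of \eqref{eq:bwz}, raises $n^{3/4}$ to $o(n)$, and needs
no bound on $\|X\|_\infty$ or $\|\theta\|_1$. The only condition that we add to those of \citet{bwz}
is the bound on $m_w(X)$, and \eqref{eq:expansion} does not need it when $s_\beta\log p=o(n)$; see
the comment after Lemma~\ref{lem:pilot}. The theorem also holds with $\|\alpha\|_0$ replaced by the
capped norm $\sum_j\min(1,|\alpha_j|/\lambda)$. In particular, if $\|\theta\|_1$ is bounded, then
$s_\beta=o(\sqrt n/\log p)$ alone gives efficiency. In the other direction, the necessity of the
conditions on $s_-$ is proved with bounded covariates and bounded $\|\theta\|_1$, so it applies
under the assumptions of \citet{bwz} as well.

Three matters remain open. First, we do not treat $p=O(n)$. Second, when $p=n^{1+o(1)}$ the
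estimator that reaches the thresholds uses the sparsity levels, and we do not know how to compute it
in polynomial time. Third, parts (i) and (ii) cover all sparsity levels, but part (iii) does not
give the exact rate when $s_-$ exceeds both $\sqrt n$ and $p^{1/2-\epsilon}$. By monotonicity in
$s_-$, this last gap disappears if $p\ge n^{2+\delta}$ for some $\delta>0$.

\newpage
\appendix
\centerline{\LARGE\bf Supplementary Materials}
\bigskip

\noindent{\bf Notations:} In the upper bounds, $c$ and $C$ are positive constants that depend only on
$M$, and ``sub-Gaussian'' means that the $\psi_2$-norm is at most $C$. We abbreviate ``with
probability tending to one'' by w.h.p. The average over a generic fold, whose size is always of
order $n$, is $\EE_n$. Discarding a bounded number of observations, we assume that $24$ divides $n$.
Programs with no feasible point return zero. We put
\[
\gamma=p/n,\qquad L=\log\gamma,\qquad H(z)=\min(z^2,1),\qquad\varepsilon=Y(1)-m_1(X).
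\]
For a set $S$ of coordinates, $D_S$ is the coordinate projection and $y_S=D_Sy$.
Assumptions~\ref{as:design} and \ref{as:tails} imply that $\|\theta\|_2\le R$ and
$\|\beta_{(w)}\|_2\le R$ whenever the corresponding model holds.

\section{Proof of Theorem \ref{thm:main}}

\subsection{Main results}

Besides Theorem~\ref{thm:adaptive}, which is proved in Section~\ref{sec:adaptive}, we need a sharper
upper bound for $p$ close to $n$ and three lower bounds.

\begin{thm}[Dimension close to $n$]\label{thm:narrow}
Let $p/n\to\infty$, $p\le n^{11/10}$ and $s_-\le\sqrt n$. There is an estimator $\tilde\tau$ for which
the remainder $\tilde\tau-\tau-n^{-1}\sum_i\psi_i$ is $O_P(s_-L/n+n^{-1/2})$. If $s_+L=o(n)$, the
remainder is $O_P(s_-L/n)+o_P(n^{-1/2})$, and $V_*$ can be estimated consistently.
\end{thm}
\begin{proof}See Section~\ref{sec:narrow}.\end{proof}

\begin{thm}[Lower bounds]\label{thm:lower}
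Let $p/n\to\infty$ and $\epsilon\in(0,1/2)$.
\begin{itemize}
\item[\rm(a)] Let $1\le s\le s_--1$ and $s\le\max(\sqrt n,p^{1/2-\epsilon})$. There is $c>0$,
depending only on $\epsilon$, such that for large $n$ every estimator errs by at least
$c\min\{1,n^{-1/2}+sL/n\}$ with probability at least $1/4$ under some $P\in\Pc$.
\item[\rm(b)] If $\limsup s_-L/\sqrt n>0$, then $V_*$ is not attainable.
\item[\rm(c)] If $\limsup s_+L/n>0$, then $V_*$ is not attainable.
\end{itemize}
\end{thm}
\begin{proof}See Section~\ref{sec:lower}.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the upper bounds in (i) and (ii). Under either condition, $s_-\le\sqrt n$ and
$\log p\le n$ for large $n$. Use $\tilde\tau$ when $p\le n^{11/10}$. Otherwise use $\hat\tau$, noting
that then $\log p\le11L$. The expansion in (ii) implies \eqref{eq:attain}, since
$x\mapsto\min(x^2,K)$ is bounded, Lipschitz and at most $x^2$. Asymptotic normality follows from
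$\EE\psi^4\le C$.

For the upper bound in (iii), the estimator $0$ suffices when $r_n=1$, which includes the case
$\log p>n$. The same two estimators cover all other cases, except $p\le n^{11/10}$ with
$\sqrt n<s_-\le p^{1/2-\epsilon}$. There $L\ge2\epsilon\log p$, so $\hat\tau$ applies again.

The lower bound in (iii) is Theorem~\ref{thm:lower}(a) with $s=s_--1$. Necessity in (ii) follows from
parts (b) and (c) of that theorem. For necessity in (i), suppose that $s_-L/\sqrt n\to\infty$ along a
subsequence, and apply part (a) with
\begin{equation}\label{eq:schoice}
s=\min\big\{s_--1,\lceil\sqrt{n/L}\,\rceil\big\}.
\end{equation}
This choice satisfies $sL\ge\min(s_-L/2,\sqrt{nL})$, so $sL/\sqrt n\to\infty$.
\end{proof}

\subsection{Auxiliary results}

In this section $(X_i,\xi_i,U_i)$ are i.i.d., $\xi$ is sub-Gaussian, and $U\in\{0,1\}$ satisfies
$\EE[U\mid X]\ge c$. We write
\[
\bar Z=(\EE_n-\EE)[\xi X],\qquad\Omega(\Yc)=\sup_{y\in\Yc}\big|(\EE_n-\EE)[UH(X'y)]\big|,
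\]
and $\Sigma=\EE[UXX']$, $\hat\Sigma=\EE_n[UXX']$. The eigenvalues of $\Sigma$ lie in $[c,C]$.

We use two standard tools. By Bernstein's inequality, a fold average of products of two sub-Gaussian
variables deviates from its mean by more than $x$ with probability at most
$2\exp(-cn\min(x^2,x))$. By symmetrization and contraction \citep[Lemma 6.3 and Theorem 4.12]{lt},
for convex increasing $F$ and independent random signs $\varsigma_i$,
\begin{equation}\label{eq:contraction}
\EE F(\Omega(\Yc))\le\EE F\Big(8\sup_{y\in\Yc}|\EE_n[\varsigma X]'y|\Big).
\end{equation}

\subsubsection{Pilot estimators}

\begin{lem}\label{lem:basic}
Let $\log p\le n\le p$. Then $\|\bar Z\|_\infty\le C\sqrt{\log p/n}$ w.h.p. For any nonrandom $D>0$,
$\Omega(\{\|y\|_1\le D\})\le CD\sqrt{\log p/n}$ w.h.p. Moreover, $\EE[UH(X'y)]\ge c\|y\|_2^2$ whenever
$\|y\|_2\le2R$.
\end{lem}
\begin{proof}
The first claim follows from Bernstein's inequality and a union bound. For the second,
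\eqref{eq:contraction} gives $\EE\exp(x\Omega)\le2p\exp(Cx^2D^2/n)$ for all $x>0$, and we apply
Markov's inequality. For the third, put $v=y/\|y\|_2$. Then
$H(X'y)\ge\|y\|_2^2\min\{(X'v)^2,1/(4R^2)\}$, and $\PP((X'v)^2\ge1/(2M))\ge c$ by the Paley--Zygmund
inequality.
\end{proof}

Let $\ell$ be either loss in the first step of Algorithm~\ref{alg}, and suppose that its model holds
with coefficient $\alpha$. Then for all $y$,
\begin{equation}\label{eq:minor}
\ell(\alpha+y)-\ell(\alpha)\ge\xi X'y+c\,UH(X'y),\qquad\EE[\xi X]=0 .
\end{equation}
For the squared loss, take $(\xi,U)=(-W\varepsilon,W)$. For the logistic loss, take
$(\xi,U)=(e-W,1)$, and use convexity together with the lower bound on the derivative of $\Lambda$
over $[-M-1,M+1]$. The next proof follows \citet{vdg}.

\begin{lem}\label{lem:pilot}
Let $\log p\le n\le p$ and $s\ge\max\{1,\sum_j\min(1,|\alpha_j|/\lambda)\}$. The pilot $\hat\alpha$
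satisfies $\|\hat\alpha-\alpha\|_2^2+\lambda\|\hat\alpha-\alpha\|_1\le Cs\lambda^2$ w.h.p.
\end{lem}
\begin{proof}
By \eqref{eq:minor} and Lemma~\ref{lem:basic}, there is $c_1>0$ such that, for large $c_\lambda$ and
$D=(8+8/c_1)s\lambda$, w.h.p.
\[
\EE_n[\ell(\alpha+y)-\ell(\alpha)]\ge c_1\|y\|_2^2-\lambda D/2
\qquad\text{for all }\|y\|_1\le D,\ \|y\|_2\le2R .
\]
Let $y=\hat\alpha-\alpha$, and if $\|y\|_1>D$, shrink $y$ until $\|y\|_1=D$. By convexity, the
penalized objective at $\alpha+y$ is at most its value at $\alpha$. The set
$S=\{j:|\alpha_j|>\lambda\}$ has $|S|\le s$ and $\|\alpha_{S^c}\|_1\le s\lambda$. Hence
$\|\alpha+y\|_1-\|\alpha\|_1\ge\|y\|_1-2\sqrt s\|y\|_2-2s\lambda$. Since
$2\lambda\sqrt s\|y\|_2\le c_1\|y\|_2^2/2+2s\lambda^2/c_1$, we obtain
\[
\frac{c_1}2\|y\|_2^2+\lambda\|y\|_1\le\frac{\lambda D}2+\Big(2+\frac2{c_1}\Big)s\lambda^2=\frac34\lambda D .
\]
Thus $\|y\|_1<D$, no shrinking took place, and the claim follows.
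\end{proof}

If $s\lambda^2\to0$, the same proof works for the unconstrained pilot, on shrinking $y$ until also
$\|y\|_2\le2R$. It then uses no bound on $\alpha$. Section~\ref{sec:adaptive} involves $m$ only
through $d$, so in this case \eqref{eq:expansion} does not need the bound on $m_w(X)$.

We record the effect of truncating the propensity index. Suppose that the logistic model holds, and
put $u=\theta-\hat\theta$ and $\delta=X'\theta-[X'\hat\theta]_{M+1}$. Since $|X'\theta|\le M$,
\begin{equation}\label{eq:delta}
|\delta|\le\min(|X'u|,2M+1),\qquad\text{and}\qquad\delta=X'u\ \text{ whenever }|X'u|\le1 .
\end{equation}
In particular, $|e-\hat e|\le|X'u|$ and $|e-\hat e-\hat e(1-\hat e)X'u|\le C(X'u)^2$.

\subsubsection{Concentration for dimensions close to $n$}

For the next two lemmas, let $\gamma\to\infty$, $\gamma\le n^{1/10}$ and $1\le s\le\sqrt n$. Put
$t=\sqrt{L/n}$ and $\kappa=\sqrt{s\log p/n}$. Since $\kappa\le n^{-1/4}\sqrt{\log p}$,
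\begin{equation}\label{eq:slack}
\gamma^{3/2}\kappa\to0,\qquad\gamma\kappa^3\sqrt{\log n}=o(n^{-1/2}),\qquad\kappa^2=o(\sqrt s\,t).
\end{equation}

\begin{lem}\label{lem:quotient}
\begin{itemize}
\item[\rm(a)] There is a constant $C_0$ with $\EE\sum_j(|\bar Z_j|-C_0t)_+^2\to0$.
\item[\rm(b)] For $\Yc=\{y:\|y\|_2\le2R,\ \|y_{S^c}\|_1\le D\}$ with nonrandom $S$ and $D$,
\[
\EE\sup_{y\in\Yc}|\bar Z'y|+\EE\,\Omega(\Yc)\le C\big(\sqrt{|S|/n}+tD\big)+o(1).
\]
\item[\rm(c)] Let $S$ be nonrandom with $|S|=o(n)$. W.h.p., for every $g\in\RR^p$ there is a vector
$h$ with $\EE_nh^2\le C\|g\|_2^2$ such that $\EE_n[UhX]-g$ vanishes on $S$ and has
$\ell_\infty$-norm at most $Ct\|g\|_2$.
\end{itemize}
\end{lem}
\begin{proof}
(a) For large $C_0$, integrating Bernstein's inequality bounds each term by $C/(n\gamma^2)$. The sum
is at most $C/\gamma$.

(b) For $y\in\Yc$,
\[
|\bar Z'y|\le2R\|\bar Z_S\|_2+2R\Big\{\sum_j(|\bar Z_j|-C_0t)_+^2\Big\}^{1/2}+C_0tD .
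\]
Take expectations and use (a). For $\Omega(\Yc)$, apply \eqref{eq:contraction} and the same bound
with $\xi=\varsigma$.

(c) Take $D=c_1/t$ in (b). Since $0\le UH\le1$, the Efron--Stein inequality shows that $\Omega(\Yc)$
has variance $O(1/n)$. For small $c_1$, Lemma~\ref{lem:basic} therefore gives w.h.p.
$y'\hat\Sigma y\ge\EE_n[UH(X'y)]\ge c$ for all unit vectors with $t\|y_{S^c}\|_1\le c_1$. By
homogeneity,
\[
\|y\|_2\le C(y'\hat\Sigma y)^{1/2}+Ct\|y_{S^c}\|_1\qquad\text{for all }y\in\RR^p .
\]
The right side is the support function of the compact convex set
\[
\{\EE_n[UhX]:\EE_nh^2\le C^2\}+\{z:z_S=0,\ \|z\|_\infty\le Ct\}.
\]
This set therefore contains the Euclidean unit ball, which is the claim.
\end{proof}

Let $\|A\|_{(s)}$ be the supremum of $x'Ay$ over unit vectors $x,y$ with at most $2s$ nonzero entries.

\begin{lem}\label{lem:sparse}
For any nonrandom $p\times p$ matrix $G$, w.h.p.
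\begin{gather*}
\|\hat\Sigma\|_\op\le C\gamma,\qquad\|G(\hat\Sigma-\Sigma)\|_{(s)}\le C\kappa\|G\|_\op,\qquad
\max_j(G\hat\Sigma G')_{jj}\le C\|G\|_\op^2,\\
\|(\EE_n-\EE)[\xi XX']\|_{(s)}\le C\kappa\sqrt{\log n}.
\end{gather*}
\end{lem}
\begin{proof}
The first three bounds follow from Bernstein's inequality and a union bound. For the first, use a
$1/4$-net of the sphere, of log-cardinality $Cp$. For the second, use $1/4$-nets of the $2s$-sparse
unit vectors, of log-cardinality $Cs\log p=Cn\kappa^2$. For the third, use the $p$ coordinates. For
the last bound, truncate $\xi$ at $C\sqrt{\log n}$. W.h.p. this alters no observation, and it alters
the mean by at most $1/n$ in operator norm. Then argue as for the second bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:adaptive}}\label{sec:adaptive}

It suffices to treat one arm and one ordering of the folds. Let
$\rho_\beta^2=\min\{1,s_\beta\log p/n\}$ and define $\rho_\theta$ likewise. Both are at least
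$n^{-1/2}$. We condition on the first fold and work on the event of Lemma~\ref{lem:pilot}. Then
$\hat q$ is bounded, $d$ is sub-Gaussian, $\EE d^2\le C\rho_\beta^2$ and
$\EE(e-\hat e)^2\le C\rho_\theta^2$. These bounds also hold when a model is not imposed. Write
$\mu_0=\EE_3[X'\hat\beta+W\hat q\hat\varepsilon]$ and $\mu_*=\EE_3[m(X)+Wq\varepsilon]$, so that
\begin{equation}\label{eq:aipw}
\mu_0-\mu_*=\EE_3[(W\hat q-1)d]+\EE_3[W(\hat q-q)\varepsilon].
\end{equation}
We must show that $\hat\mu-\mu_*=O_P(\rho_-^2+\rho_+/\sqrt n)$.

\textbf{Step 1:} feasibility. Put $b^*=q-\hat q$ and $h^*=e\hat q^2d$. We have $\EE[(Wq-1)X]=0$ and
\[
\hat e(1-\hat e)h^*=e(\hat q-1)d=\EE[W(\hat q-1)\hat\varepsilon\mid X].
\]
By Lemma~\ref{lem:basic}, $b^*$ and $h^*$ are feasible w.h.p. Hence
\begin{equation}\label{eq:N}
N_b\le\EE_3(b^*)^2=O_P(\rho_\theta^2),\qquad N_h\le\EE_3(h^*)^2=O_P(\rho_\beta^2).
\end{equation}
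If $\rho_-=1$, the result follows from \eqref{eq:aipw} and \eqref{eq:N}. Assume from now on that
$\rho_-<1$.

\textbf{Step 2:} the case $s_\beta\le s_\theta$. Here $d=X'(\beta-\hat\beta)$, and
\[
\mu_0+C_b-\mu_*=\EE_3[\{W(\hat q+\hat b)-1\}X]'(\beta-\hat\beta)+\EE_3[W(\hat b-b^*)\varepsilon].
\]
The first term is at most $\lambda\|\beta-\hat\beta\|_1\le C\rho_\beta^2$ in absolute value. The
vector $\hat b$ depends on the third fold only through the pairs $(X_i,W_i)$. Given these, the second
term is centered, so it is $O_P(\rho_\theta/\sqrt n)$ by \eqref{eq:N}. The same conditioning and the
Cauchy--Schwarz inequality give
\[
|C_b|\le|\EE_3[W\hat bd]|+|\EE_3[W\hat b\varepsilon]|\le\sqrt{N_b}\;O_P(\rho_\beta+n^{-1/2}).
\]
By \eqref{eq:clip}, $[C_b]_{N_b}=C_b+O_P(\rho_\beta^2)$. Finally,
$|[C_h]_{N_h}|\le N_h=O_P(\rho_\beta^2)$.

\textbf{Step 3:} the case $s_\theta<s_\beta$. Using $W\hat q-1=(W-\hat e)\hat q$ and
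$\hat qd-h^*=-(e-\hat e)\hat q^2d$, we obtain
\begin{align*}
\mu_0+C_h-\mu_*={}&\EE_3[(e-\hat e)(h^*-\hat h)]-\EE_3[(e-\hat e)^2\hat q^2d]\\
&+\EE_3[(W-e)(\hat qd-\hat h)]+\EE_3[W(\hat q-q)\varepsilon].
\end{align*}
Let $u=\theta-\hat\theta$. Since $h^*$ and $\hat h$ are both feasible, \eqref{eq:delta} bounds the
first term by
\[
2\lambda\|u\|_1+C\{\EE_3(X'u)^4\}^{1/2}\{\EE_3(h^*-\hat h)^2\}^{1/2}=O_P(\rho_\theta^2).
\]
The second term is $O_P(\EE[(X'u)^2|d|])=O_P(\rho_\theta^2)$. The vector $\hat h$ depends only on the
first two folds and the covariates of the third. Given these, the third term is centered, so it is
$O_P(\rho_\beta/\sqrt n)$. The last term is $O_P(\rho_\theta/\sqrt n)$. As in Step 2,
\[
|C_h|\le|\EE_3[(e-\hat e)\hat h]|+|\EE_3[(W-e)\hat h]|\le\sqrt{N_h}\;O_P(\rho_\theta+n^{-1/2}),
\]
so $[C_h]_{N_h}=C_h+O_P(\rho_\theta^2)$. Also $|[C_b]_{N_b}|\le N_b=O_P(\rho_\theta^2)$. This proves
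\eqref{eq:expansion}.

\textbf{Step 4:} the variance. The contribution of the treated arm to $\hat\psi-\psi$ is
$(W\hat q-1)d+W(\hat q-q)\varepsilon$, whose second moment is at most
$C\{\EE d^2+\EE(e-\hat e)^2\}$. If $\rho_+\to0$, this tends to zero and $\hat\tau$ is consistent, so
$n^{-1}\sum_i(\hat\psi_i-\psi_i)^2=o_P(1)$. Since $\EE\psi^4\le C$, it follows that
$\hat V=V_*+o_P(1)$.\qed

\subsection{Proof of Theorem \ref{thm:narrow}}\label{sec:narrow}

Let $s=s_-$, and define $t$ and $\kappa$ as before Lemma~\ref{lem:quotient}. We use eight folds and
treat one arm. The first fold gives pilots, folds two to seven give an estimate $\hat B$ of the bias
\eqref{eq:bias}, and the eighth gives the AIPW average. The final estimator averages over the eight
cyclic orderings. The constants in the programs below are large enough and depend only on $M$.

\subsubsection{Reduction to a sparse regression}

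For the sparser model, take the pilot of Algorithm~\ref{alg} and keep its $s$ largest entries. This
at most doubles the $\ell_2$ error. By Lemma~\ref{lem:pilot}, the true coefficient minus the pilot
is a vector $u$ with $\|u\|_0\le2s$ and, w.h.p., $\|u\|_2\le C\kappa$.

For the other model, minimize the unpenalized loss over
$\{\|\alpha\|_2\le R,\ \|\alpha\|_1\le R\sqrt{s_+}\}$. When $s_+<\infty$, this set contains the true
coefficient. By \eqref{eq:minor}, Lemma~\ref{lem:basic} and Lemma~\ref{lem:quotient}(b) with
$S=\emptyset$, the squared $\ell_2$ error is then $O_P(t\sqrt{s_+})+o_P(1)$.

Define $\hat e$, $\hat q$ and $\hat\varepsilon$ as in Algorithm~\ref{alg}, and let
$\rho^2=\EE d^2+\EE(e-\hat e)^2$, with expectations conditional on the pilots. Then $\rho\le C$, and
$\rho=o_P(1)$ if $s_+L=o(n)$. We condition on the pilots from now on.

\begin{lem}\label{lem:reduce}
There are observable variables $T$, $U$, $\xi$ and $\eta$ with the following properties.
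\begin{itemize}
\item[\rm(a)] $U\in\{0,1\}$, $\EE[U\mid X]\ge c$ and $T=U\{X'u+r(X)+\zeta\}$. Here
$|r(X)|\le C|X'u|^3$, and $\zeta$ is centered and sub-Gaussian given $(X,U)$.
\item[\rm(b)] $\xi$ and $\eta$ are sub-Gaussian. With $g=\EE[\xi X]$ and $\Gamma=\EE[\eta XX']$, we have
$\|g\|_2\le C\rho$, $\|\Gamma\|_\op\le C$ and $B=g'u+u'\Gamma u+O(\kappa^3)$.
\end{itemize}
\end{lem}
\begin{proof}
If the outcome model is the sparser one, take $U=W$, $T=W\hat\varepsilon$, $\xi=W\hat q-1$ and
$\eta=0$.

Otherwise, draw $U$ from the Bernoulli law with mean $|W-\hat e|$, and put $T=2U(2W-1)$. Given $X$ and
$U=1$, the odds of treatment are $e(1-\hat e)/\{(1-e)\hat e\}=\exp(\delta)$. Thus
$\EE[T\mid X,U=1]=2\tanh(\delta/2)$, and (a) follows from \eqref{eq:delta}. Put
$\xi=W(\hat q-1)\hat\varepsilon$ and $\eta=-\xi/2$. Since $1-\hat e/e=(1-\hat e)\{1-\exp(-\delta)\}$,
\[
B=\EE[\hat q(1-\hat e/e)\,ed]=\EE[\xi\{1-\exp(-\delta)\}].
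\]
By \eqref{eq:delta}, $1-\exp(-\delta)=X'u-(X'u)^2/2+O(|X'u|^3)$, which gives the expansion of $B$.

In both cases $\EE[\xi\mid X]$ has $L^2$ norm at most $C\rho$, and this bounds $\|g\|_2$. The bound on
$\Gamma$ follows from H\"older's inequality.
\end{proof}

On any fold other than the first, part (a) gives
\begin{equation}\label{eq:score}
\EE_n[TX]=\hat\Sigma u+f+\nu,\qquad f=\EE_n[UrX],\qquad\nu=\EE_n[U\zeta X].
\end{equation}
Here $\|f\|_2\le\|\hat\Sigma\|_\op^{1/2}(\EE_nr^2)^{1/2}=O_P(\sqrt\gamma\kappa^3)$. Given the pairs
$(X_i,U_i)$, each $y'\nu$ is centered and sub-Gaussian with variance proxy $Cy'\hat\Sigma y/n$.

\subsubsection{Screening and quadratic forms}

\begin{lem}\label{lem:screen}
Let $A$ be a known matrix with $\|A\|_\op\le C$. From one fold we can compute a set $S$ with
$|S|=o_P(n)$ and $\|(Au)_{\supp(u)\setminus S}\|_2=O_P(\sqrt s\,t)$.
\end{lem}
\begin{proof}
Using only $\hat\Sigma$, choose $G$ with
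\[
\|G\|_\op\le C,\qquad\max_j(G\hat\Sigma G')_{jj}\le C,\qquad\|G\hat\Sigma-A\|_{(s)}\le C\kappa .
\]
By Lemma~\ref{lem:sparse}, $A\Sigma^{-1}$ is feasible w.h.p. Let $z=G\,\EE_n[TX]$ and
$S=\{j:|z_j|>C_1t\}$.

Each coordinate of $G\nu$ has conditional variance proxy $C/n$. For large $C_1$, the expected number
of these coordinates that exceed $C_1t/2$ in absolute value is at most $2p\gamma^{-2}=o(n)$. The
vector $z-G\nu$ has norm $O_P(\gamma\kappa)$, so at most $O_P(\gamma^2\kappa^2/t^2)=o_P(n)$ of its
coordinates exceed $C_1t/2$. Hence $|S|=o_P(n)$.

Next, $Au=z-G\nu-(G\hat\Sigma-A)u-Gf$. Restricted to $\supp(u)\setminus S$, the four terms have norms
at most $C_1t\sqrt{2s}$, $O_P(\sqrt{s/n})$, $C\kappa^2$ and $O_P(\sqrt\gamma\kappa^3)$. By
\eqref{eq:slack}, each is $O_P(\sqrt s\,t)$.
\end{proof}

\begin{lem}\label{lem:quad}
Let $A$ be a known matrix with $\|A\|_\op\le C$. From folds six and seven we can estimate $u'Au$ with
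error $O_P(\|A\|_F/n)+o_P(n^{-1/2})$.
\end{lem}
\begin{proof}
Choose $G$ to minimize $\Phi(G)=\|\hat\Sigma_6^{1/2}G\hat\Sigma_7^{1/2}\|_F$ subject to
$\|G\|_\op\le C$ and $\|\hat\Sigma_6G\hat\Sigma_7-A\|_{(s)}\le C\gamma\kappa$. For
$G^*=\Sigma^{-1}A\Sigma^{-1}$,
\[
\hat\Sigma_6G^*\hat\Sigma_7-A=(\hat\Sigma_6-\Sigma)G^*\hat\Sigma_7+\Sigma G^*(\hat\Sigma_7-\Sigma).
\]
Lemma~\ref{lem:sparse}, applied to the first term conditionally on fold seven, shows that $G^*$ is
feasible w.h.p. By independence of the folds, $\EE\Phi(G^*)^2=\|\Sigma^{1/2}G^*\Sigma^{1/2}\|_F^2\le C\|A\|_F^2$.
Hence $\Phi(G)=O_P(\|A\|_F)$.

The estimate is $\EE_6[TX]'G\,\EE_7[TX]$, which we expand by \eqref{eq:score}. First,
\[
(\hat\Sigma_6u+f_6)'G(\hat\Sigma_7u+f_7)=u'Au+O_P(\gamma\kappa^3+\gamma^{3/2}\kappa^4).
\]
Given the pairs $(X_i,U_i)$, the vectors $\nu_6$ and $\nu_7$ are independent and centered, with
covariances at most $C\hat\Sigma_6/n$ and $C\hat\Sigma_7/n$. The two terms that are linear in them are
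therefore $O_P(\gamma^{3/2}\kappa/\sqrt n)$, and $\nu_6'G\nu_7=O_P(\Phi(G)/n)$. Now use
\eqref{eq:slack}.
\end{proof}

\subsubsection{Estimating the bias}

\textbf{Step 1:} screening. From the second fold, compute $\hat g=\EE_2[\xi X]$. Let $\check\Gamma$ be
a symmetric matrix with $\|\check\Gamma\|_\op\le C$ that is closest to $\EE_2[\eta XX']$ in
$\|\cdot\|_{(s)}$. By Lemma~\ref{lem:sparse} and \eqref{eq:slack},
$u'(\check\Gamma-\Gamma)u=o_P(n^{-1/2})$.

Apply Lemma~\ref{lem:screen} to the third fold with $A=I$, and call the result $S_0$. Then
\begin{equation}\label{eq:missed}
\|u_{S_0^c}\|_2=O_P(\sqrt s\,t),\qquad\|u_{S_0^c}\|_1=O_P(st).
\end{equation}
Apply it to the fourth fold with $A=\check\Gamma D_{S_0}$, and let $S_1$ be the union of the result
with $S_0$.

\textbf{Step 2:} the quadratic term. We have
\[
u'\check\Gamma u-u_{S_1}'\check\Gamma u_{S_1}
=2u_{S_1^c}'\check\Gamma u_{S_0}+2u_{S_1^c}'\check\Gamma u_{S_1\setminus S_0}+u_{S_1^c}'\check\Gamma u_{S_1^c}.
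\]
The first term is $O_P(st^2)$ by \eqref{eq:missed} and the second screening. The other two are at most
$C\|u_{S_0^c}\|_2^2=O_P(st^2)$. The matrix $A=D_{S_1}\check\Gamma D_{S_1}$ has
$\|A\|_F^2\le C|S_1|=o_P(n)$. Lemma~\ref{lem:quad} thus gives an estimate $\hat Q$ with
\[
\hat Q-u'\Gamma u=O_P(st^2)+o_P(n^{-1/2}).
\]

\textbf{Step 3:} the linear term. On the fifth fold, let $\hat h$ minimize $\EE_5h^2$ subject to
\[
(\EE_5[UhX]-\hat g)_{S_0}=0,\qquad\|\EE_5[UhX]-\hat g\|_\infty\le Ct .
\]
To bound $\hat h$, write $\hat g=g_1+g_2$, where $g_2$ vanishes on $S_0$ and has entries
$[\hat g_j-g_j]_{C_0t}$ elsewhere. The set $S_0$ is independent of $\hat g$, so
$\|(\hat g-g)_{S_0}\|_2^2=O_P(|S_0|/n)=o_P(1)$. With Lemma~\ref{lem:quotient}(a), this gives
$\|g_1\|_2\le C\rho+o_P(1)$. Lemma~\ref{lem:quotient}(c), applied to $g_1$ conditionally on $S_0$,
shows that the program is feasible w.h.p. and that $(\EE_5\hat h^2)^{1/2}\le C\rho+o_P(1)$. Now
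\[
\EE_5[\hat hT]-g'u=(\EE_5[U\hat hX]-\hat g)'u+(\hat g-g)'u+\EE_5[U\hat hr]+\EE_5[U\hat h\zeta].
\]
The first term is at most $Ct\|u_{S_0^c}\|_1=O_P(st^2)$. The second is $O_P(\kappa/\sqrt n)$ and the
third is $O_P(\kappa^3)$. The vector $\hat h$ depends on the fifth fold only through the pairs
$(X_i,U_i)$, so the last term is $O_P(\rho/\sqrt n)+o_P(n^{-1/2})$.

\textbf{Step 4:} conclusion. Put $\hat B=\EE_5[\hat hT]+\hat Q$ and
$\tilde\mu=\EE_8[X'\hat\beta+W\hat q\hat\varepsilon]-\hat B$. By the identity \eqref{eq:aipw}, the AIPW
average equals $\EE_8[m(X)+Wq\varepsilon]+B+O_P(\rho/\sqrt n)$. Since $st^2=sL/n$,
\[
\tilde\mu-\EE_8[m(X)+Wq\varepsilon]=O_P\big(sL/n+\rho/\sqrt n\big)+o_P(n^{-1/2}).
\]
Averaging over the orderings and subtracting the two arms gives both bounds on the remainder. If
$s_+L=o(n)$, then $\rho=o_P(1)$, and Step 4 of Section~\ref{sec:adaptive} shows that the plug-in
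variance estimate is consistent.\qed

\subsection{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

In this section constants are absolute unless stated otherwise, and the letters $a,b,g,t$ are
given new meanings.

\subsubsection{Three families of alternatives}

Under the reference law $P_0$, the first coordinate of $X$ is $1$ and the others are independent
random signs. Independently of $X$ and of each other, $W$ is a fair coin and $Y(1)$ is standard
normal, with density $\varphi$. Throughout, $Y(0)=0$.

Given $s\le p/2$, select $s$ disjoint blocks of $N=\lfloor(p-1)/s\rfloor\ge p/(2s)$ nonconstant
coordinates. For $J\in\{1,\dots,N\}^s$, let $Z=Z_J=s^{-1/2}\sum_{l=1}^sX_{l,J_l}$, where $X_{l,j}$ is
coordinate $j$ of block $l$. Let $0<a\le b$ be smaller than a suitable absolute constant, and define
\[
\omega(z)=(1-8a|z|)_+^2\big/\EE_0(1-8a|Z|)_+^2,\qquad\text{so that}\qquad1-16a|z|\le\omega(z)\le2 .
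\]
Under $P_J$, the covariates have density $\omega(Z)$ with respect to their law under $P_0$. Given $X$,
the treatment is Bernoulli with mean $e(Z)$, and $Y(1)$ is independent of it with density
$\varphi(y)\{1+g(Z)k(y)\}$. We use three specifications:
\[
\begin{array}{ccccc}
&e(z)&g(z)&k(y)&\\\hline
\mathrm{(A)}&\Lambda(az)&az-\Delta&\exp(1/2)\sin y&a=b\\
\mathrm{(B)}&1/2&az&\exp(1/2)\sin y&a=b\\
\mathrm{(C)}&\Lambda(az)&b\tanh(z)/\Lambda(az)&\exp(-1/2)-\cos y&a=c_1b
\end{array}
\]
Here $\Delta=\EE_J[aZ\tanh(aZ/2)]$, which does not depend on $J$, and $c_1$ is chosen below. On the
support of $\omega$ we have $|aZ|\le1/8$ and $|g|\le1/4$, so $|gk|\le1/2$. Also $\int k\varphi=0$.
Let $P_{J,t}$ and $P_{0,t}$ be the laws obtained by adding $t\in[-1,1]$ to $Y(1)$.

\begin{lem}\label{lem:family}
All these laws satisfy Assumptions~\ref{as:design} and \ref{as:tails} and the model
\eqref{eq:model}. Under $P_{0,t}$ we have $\theta=0$, $\|\beta_{(1)}\|_0\le1$, $\tau=t$ and $V_*=2$.
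Under $P_{J,t}$:
\begin{itemize}
\item[\rm(A)] $\|\theta\|_0=s$, $\|\beta_{(1)}\|_0\le s+1$, $\tau=t-\Delta$ with
$a^2/8\le\Delta\le a^2$, and $V_*\le2+4a^2$;
\item[\rm(B)] $\theta=0$, $\|\beta_{(1)}\|_0\le s+1$, $\tau=t$ and $V_*\le2-a^2/2$;
\item[\rm(C)] $\|\theta\|_0=s$, $\|\beta_{(1)}\|_0\le1$, $\tau=t$ and $V_*\le2-a^2/2$.
\end{itemize}
\end{lem}
\begin{proof}
The claims about $P_{0,t}$ are immediate. Since $\omega\le2$, the design is sub-Gaussian under $P_J$.
For a unit vector $v$ we have $\EE_0(X'v)^4\le3$, so $\EE_J(X'v)^2\ge1-16\sqrt3\,a\ge1/2$. Overlap and
the tail conditions follow from $|aZ|\le1/8$ and $|gk|\le1/2$. Under $P_J$ the variable $Z$ is
symmetric, $1/2\le\EE_JZ^2\le2$, and $\EE_J[1/\Lambda(aZ)]=1+\EE_J\cosh(aZ)\le2+2a^2$.

In (A) and (B), $\int yk\varphi=1$ and $\int y^2k\varphi=0$. So $Y(1)$ has conditional mean $t+g(Z)$,
which is linear in $X$, and conditional variance $1-g(Z)^2$. Therefore
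$V_*=a^2\EE_JZ^2+\EE_J[(1-g^2)/e]$. This is at most $2+4a^2$ in (A), and equals $2-a^2\EE_JZ^2$ in
(B). The bounds on $\Delta$ follow from $x^2/4\le x\tanh(x/2)\le x^2/2$ for $|x|\le1/8$.

In (C), $\int yk\varphi=0$ and $\int y^2k\varphi=\exp(-1/2)$. So $Y(1)$ has conditional mean $t$ and
conditional variance $1+\exp(-1/2)g(Z)$. The odd part of $\Lambda(x)^{-2}$ is $-2\sinh x-\sinh2x$.
Hence
\[
V_*=\EE_J[1/e]+\exp(-1/2)\,b\,\EE_J[\tanh(Z)/e^2]\le2+2a^2-4\exp(-1/2)\,ab\,\EE_J[Z\tanh Z].
\]
The last expectation is at least $\EE_0[Z\tanh Z]-16a$, which exceeds a positive absolute constant by
the Paley--Zygmund inequality. A small enough $c_1$ gives the claim.
\end{proof}

\subsubsection{Information in the mixtures}

The likelihood ratio of one observation under $P_J$ with respect to $P_0$ is $\Lc_J=\Lc(Z_J,W,Y)$,
where
\[
\Lc(z,1,y)=2\omega(z)e(z)\{1+g(z)k(y)\},\qquad\Lc(z,0,y)=2\omega(z)\{1-e(z)\}.
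\]
The score for $t$ at $t=0$ is $WY+\Gc_J/\Lc_J$, where $\Gc_J=\Gc(Z_J,W,Y)$ and
$\Gc(z,w,y)=-2w\,\omega(z)e(z)g(z)\dot k(y)$. Note that $|\Gc|\le C\Lc$.

In all three families, $\EE_Je=1/2$ and $\EE_J[eg]=0$. Hence $\Lc_J-1$ and $\Gc_J$ have mean zero under
$P_0$ given $(W,Y)$. The function $\sqrt\omega$ is bounded and $Ca$-Lipschitz. On its support, the
other factors of $\Lc$ are $Cb$-Lipschitz in $z$ and bounded away from zero and infinity. So
$\sqrt\Lc$, $\Lc$ and $\Gc$ are $Cb$-Lipschitz in $z$.

Let $v(J,J')$ be the fraction of blocks in which $J$ and $J'$ agree. For $F=\Lc-1$ or $F=\Gc$,
\begin{equation}\label{eq:overlap}
\EE_0[F_JF_{J'}]\le Cb^2\,v(J,J').
\end{equation}
To see this, condition on $(W,Y)$ and on the part of $Z_J$ that is shared with $Z_{J'}$. Then $F_J$ and
$F_{J'}$ are independent with a common mean. Given $(W,Y)$, that mean is a centered $Cb$-Lipschitz
function of the shared part, whose variance is $v(J,J')$.

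Let $Q_t$ be the average of $P_{J,t}^n$ over all $J$. The quantities in the next lemma do not depend
on $t$, because $t$ is a location parameter.

\begin{lem}\label{lem:info}
There is $c_0>0$ with the following properties.
\begin{itemize}
\item[\rm(a)] If $s^2=o(p)$ and $b^2\le c_0\min\{1,s\log(p/s^2)/n\}$, then the total variation distance
between $Q_t$ and $P_{0,t}^n$ tends to zero.
\item[\rm(b)] In families {\rm(B)} and {\rm(C)}, if $s\le n$ and $b^2\le c_0\min\{1,sL/n\}$, then the
Fisher information for $t$ in $\{Q_t\}$ is $n(1/2+o(1))$.
\end{itemize}
\end{lem}
\begin{proof}
(a) For independent uniform $J$ and $J'$, the count $s\,v(J,J')$ is binomial with parameters $s$ and
$1/N$. By \eqref{eq:overlap}, for small $c_0$,
\[
1+\chi^2(Q_0\,\|\,P_0^n)\le\EE\exp\{Cnb^2v(J,J')\}\le\exp\Big\{\frac sN\exp(Cnb^2/s)\Big\}
\le\exp\big\{2\sqrt{s^2/p}\big\}\to1 .
\]

(b) Let $J$ be uniform, and let $O_1,\dots,O_n$ be drawn from $P_J$.

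\textbf{Step 1:} reduction to one observation. The score of the mixture is $\sum_i\sigma_i$, where
$\sigma_i$ is the posterior mean of the score of $O_i$. Consider the map that acts on a treated
observation by changing the sign of $Y$, and in family (B) also the signs of the nonconstant
covariates. It preserves $P_0$ and every $\Lc_J$, and it reverses the score. Applied to $O_i$ alone,
it therefore preserves the joint law and the posterior, reverses $\sigma_i$, and fixes the other
$\sigma_j$. So the $\sigma_i$ are uncorrelated, and the information equals $n\EE\sigma_1^2$.

Let $\bar\Lc$ and $\bar\Gc$ be the averages of $\Lc_J$ and $\Gc_J$ over the posterior of $J$ given
$O_2,\dots,O_n$. Given those observations, $O_1$ has density $\bar\Lc$, and
$\sigma_1=W_1Y_1+\bar\Gc/\bar\Lc$. By $|\bar\Gc|\le C\bar\Lc$ and \eqref{eq:overlap},
\[
\EE(\sigma_1-W_1Y_1)^2=\EE\,\EE_0[\bar\Gc^2/\bar\Lc]\le C\,\EE\,\EE_0|\bar\Gc|\le C\{\EE\,v(J,J')\}^{1/2}.
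\]
Here $J'$ is drawn from the same posterior, independently of $J$ given $O_2,\dots,O_n$. Since
$\EE(W_1Y_1)^2=1/2$, it remains to show that $\PP(J_l'=J_l)\to0$ uniformly in $l$.

\textbf{Step 2:} the support cannot be recovered. Condition on all entries of $J$ except $J_l$. Let
$\Lc_+$ and $\Lc_-$ be the values of $\Lc_J$ when $X_{l,J_l}$ is set to $1$ and to $-1$. The law $P_*$
with likelihood ratio $(\Lc_++\Lc_-)/2$ does not depend on $J_l$, and
\[
\chi^2(P_J\,\|\,P_*)=\EE_0\frac{(\Lc_+-\Lc_-)^2}{2(\Lc_++\Lc_-)}
\le\EE_0\big(\sqrt{\Lc_+}-\sqrt{\Lc_-}\big)^2\le Cb^2/s .
\]
The index $J_l'$ is a randomized function of $O_2,\dots,O_n$. Two applications of the Cauchy--Schwarz
inequality give
\[
\PP(J_l'=J_l)\le\frac1N\sum_{j=1}^N\big\{\exp(Cnb^2/s)\,P_*^{n-1}(J_l'=j)\big\}^{1/2}
\le\big\{\exp(Cnb^2/s)/N\big\}^{1/2}.
\]
For small $c_0$ we have $\exp(Cnb^2/s)\le\sqrt\gamma$, while $N\ge\gamma/2$. The bound tends to zero.
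\end{proof}

\subsubsection{Proof of the three lower bounds}

We use the van Trees inequality \citep{gl} in the following form. Suppose that a smooth family has
Fisher information $nI$ for $t$, and that $h=\sqrt n\,t$ has prior density
$K^{-1}\cos^2(\pi h/(2K))$ on $[-K,K]$. Then every estimator $T$ satisfies
\begin{equation}\label{eq:vt}
\EE(T-h)^2\ge(I+\pi^2/K^2)^{-1}.
\end{equation}

\textbf{Part (a).} The hypothesis gives $s^2=o(p)$ and $\log(p/s^2)\ge2\epsilon L$. Use family (A) with
$a^2=2\epsilon c_0\min\{1,sL/n\}$. By Lemma~\ref{lem:info}(a), no test separates $P_0^n$ from $Q_0$.
We have $\tau=0$ under $P_0$ and $\tau=-\Delta$ under every $P_J$. So every estimator errs by at least
$\Delta/2\ge a^2/16$ with probability $1/2-o(1)$ under one of these laws.

The laws $P_{0,0}^n$ and $P_{0,1/\sqrt n}^n$ have Kullback--Leibler divergence $1/4$. By Pinsker's
inequality, every estimator errs by at least $1/(2\sqrt n)$ with probability at least $1/4$ under one
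of them. The larger of the two bounds gives the claim. For the choice \eqref{eq:schoice},
$\|\theta\|_1=a\sqrt s$ is bounded, as stated after Theorem~\ref{thm:adaptive}.

\textbf{Part (b).} Pass to a subsequence on which $s_-L\ge c\sqrt n$, and choose $s$ by
\eqref{eq:schoice}. Then $s\le\sqrt n$ for large $n$, and $sL\ge c_2\sqrt n$ for some $c_2\in(0,1]$.
Use family (A) with $a^2=c_0c_2/\sqrt n$. Lemma~\ref{lem:info}(a) applies, and
$\Delta_*=\sqrt n\Delta$ lies in $[c_0c_2/8,1]$.

Suppose that $\bar\tau$ satisfies \eqref{eq:attain}. Fix $K$ and put $T=[\sqrt n\bar\tau]_{K+1}$. By
Lemma~\ref{lem:family} and \eqref{eq:attain} with truncation level $4(K+1)^2$, uniformly in
$|h|\le K$ and with $t=h/\sqrt n$,
\[
\EE_{P_{0,t}^n}(T-h)^2\le2+o(1),\qquad\EE_{Q_t}(T-h+\Delta_*)^2\le2+o(1).
\]
Since $T$ is bounded, the second inequality also holds under $P_{0,t}^n$. Averaging the two gives
\[
\EE_{P_{0,t}^n}(T+\Delta_*/2-h)^2\le2-\Delta_*^2/4+o(1).
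\]
The family $\{P_{0,t}^n\}$ has $I=1/2$, so this contradicts \eqref{eq:vt} for large $K$.

\textbf{Part (c).} Pass to a subsequence on which $s_+L\ge cn$ and the same model is the denser one
throughout. Use family (B) if it is the outcome model, and family (C) otherwise. Take
$s=\min(s_+-1,n)$. Then $sL/n$ is bounded away from zero, so Lemma~\ref{lem:info}(b) applies with a
fixed $b>0$. Every $P_{J,t}$ belongs to $\Pc$ and has $\tau=t$ and $V_*\le2-a^2/2$.

If $\bar\tau$ satisfies \eqref{eq:attain}, then $T=[\sqrt n\bar\tau]_K$ has
$\EE_{Q_t}(T-h)^2\le2-a^2/2+o(1)$ uniformly in $|h|\le K$. Since $I=1/2+o(1)$ and $a$ is fixed, this
contradicts \eqref{eq:vt} for large $K$.\qed

\end{document}
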